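# Laver tables and uniform reflection for set theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Laver tables are finite left distributive algebras given by a simple recursion. Assuming a nontrivial elementary embedding of a rank into itself, Laver proved that the periods of their first rows tend to infinity. We show that this arithmetical statement implies, over Peano arithmetic, the uniform $\Sigma_1$-reflection principle for ZFC. Hence ZFC, if consistent, does not prove it.

The proof rests on a reduction property for a reflection rule over transfinitely iterated definitions. It turns a ZFC-proof of a false $\Sigma_1$-sentence into an unending process of copying finite diagrams. We then carry out this process in the algebra of the tables, below a fixed critical point, where it has to stop.

## 1 Introduction

The method of reflection algebras, introduced by Beklemishev [Be1], reduces the soundness of a theory to a combinatorial property of an algebra. For Peano arithmetic this gives the Worm principle [Be2]. Beklemishev and Pakhomov [BP] extended the method to theories of iterated truth of predicative strength, and Pakhomov and Lazar [PL] extended it to bar induction. One would like to have an algebra whose combinatorics accounts in the same way for the soundness of set theory. We show that a well-known algebra, discovered for other reasons, has this property.

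The *Laver table* $A_n$ is the set $\{1,\dots,2^n\}$ with the unique operation satisfying
$$a*1\equiv a+1 \pmod{2^n},\qquad a*(b*c)=(a*b)*(a*c).$$
Its rows are periodic. Let LT be the $\Pi_2$-sentence saying that the period of the row $1*1,1*2,\dots$ is unbounded as $n$ grows. Laver [La], using a theorem of Steel, derived LT from the existence of a nontrivial elementary embedding $V_\lambda\to V_\lambda$. Dougherty and Jech [DJ], building on [Do], showed that LT is unprovable in primitive recursive arithmetic. Qi [Qi] obtained much larger lower bounds for the associated functions by copying finite patterns of embeddings. To our knowledge, it has remained open whether LT is provable in ZFC.

Our main result, Theorem 4, is
$$\mathrm{PA}+\mathrm{LT}\vdash \Sigma_1\text{-}\mathrm{RFN}(\mathrm{ZFC}).$$
Thus some hypothesis beyond ZFC is necessary for Laver's theorem. We do not determine the exact strength of LT.

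There are two new ingredients. The first is a cut-elimination theorem that replaces reflection of formulas by reflection of finite diagrams. Its main step is an analog of the reduction property of [BP, Section 4]: a formula is reflected by reflecting its derivation at a lower level. The second is a way of simulating downward reflection in the algebra of the tables, where embeddings only move things upward and only finitely many points lie below any bound.

Several ideas are borrowed. The derivations combine Schütte's predicative cut elimination, Mints's repetition rule, Buchholz's finite notations [Bu] and Girard's functorial treatment of ordinals [Gi]. Reflection rules have been eliminated by other means by Rathjen [Ra] and Arai [Ar]. Copying of finite patterns is central in Carlson [Ca], and Friedman [Fr] obtains set theory from recursion together with indiscernibility. Lemma 2.1 is due to Dougherty and Jech. Moving a configuration of critical points into a gap is a technique of [Do] and [Qi].

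The paper is organized as follows. Section 2 recalls the algebra. Section 3 interprets ZFC in a theory of ordinals. Sections 4 and 5 introduce the calculus and prove its reduction property. Section 6 shows that certain processes in the algebra terminate, and Section 7 interprets the calculus by such processes. Section 8 puts these results together.

## 2 Preliminaries: tables and embeddings

We use the following elementary facts about the tables [De, DJ].

- Reduction modulo $2^n$ is a homomorphism $A_{n+1}\to A_n$. We have $2^n*b=b$, and for $a<2^n$ all entries of row $a$ exceed $a$.
- The period of row $a$ is a power $2^{o_n(a)}$, and $a*b=2^n$ iff this period divides $b$. The period of an element of $A_{n+1}$ is either that of its reduction or twice that.
- There is an associative operation $\circ$, preserved by reduction, such that $(a\circ b)*c=a*(b*c)$, $\;a*(b\circ c)=(a*b)\circ(a*c)$ and $a\circ b=(a*b)\circ a$.

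An *embedding* is a term built from a letter $j$ by $\cdot$ and $\circ$. We evaluate it in $A_n$ by reading $j$ as $1$ and $\cdot$ as $*$. Write $a\equiv_n b$ if the values agree in $A_n$, and identify terms that agree in all tables. Call $a$ *trivial* in $A_n$ if its value is $2^n$. In this context natural numbers are called *ordinals*.

From now on we reason in $\mathrm{PA}+\mathrm{LT}$.

**Lemma 2.1.** *For every embedding $a$ there is a largest $n$, denoted $\operatorname{cr}a$, such that $a$ is trivial in $A_n$. For every $\alpha$ there is a largest $n$, denoted $a(\alpha)$, with $o_n(a)\le\alpha$. Moreover:*

1. *The map $\alpha\mapsto a(\alpha)$ is strictly increasing and first moves $\operatorname{cr}a$. Also $(a\circ b)(\alpha)=a(b(\alpha))$.*
2. *$a(\operatorname{cr}b)=\operatorname{cr}(a\cdot b)$ and $a(b(\alpha))=(a\cdot b)(a(\alpha))$. If $b\equiv_\alpha c$, then $a\cdot b\equiv_{a(\alpha)}a\cdot c$.*
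3. *The relations $\equiv_\alpha$ are congruences that get finer as $\alpha$ grows, and $a\cdot b\equiv_{\operatorname{cr}a}b$. If $a\equiv_\alpha b$ and $a(\beta)<\alpha$, then $b(\beta)=a(\beta)$.*

**Proof.** Put $j_0=j$ and $j_{i+1}=j_i\cdot j_i$. Distributivity gives $j_i\cdot j_k=j_{k+1}$ for $i\le k$. By LT, if $b$ is nontrivial in some table, then so is $j\cdot b$. Hence every $j_k$ is nontrivial in some table.

If $a$ does not contain $\circ$, induction on $a$ gives $a\cdot j_k=j_{k+1}$ for all large $k$. Were $a$ trivial everywhere, we would have $j_k=j_k\cdot j_k$, which fails wherever $j_k$ is nontrivial. Every embedding is a composition of such terms. A composition is trivial only if its factors are, since only the last row is a permutation. So $\operatorname{cr}a$ always exists.

Every $\alpha$ is $\operatorname{cr}b$ for some $b$, and then $a\cdot b$ is trivial in $A_n$ iff $o_n(a)\le\alpha$. So $a(\alpha)$ exists and equals $\operatorname{cr}(a\cdot b)$. The equations now follow from the laws for $*$ and $\circ$. The remaining claims follow from the facts about periods. $\square$

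A statement is *positive* if it is built from $=,<,\le,\equiv$ and the operations above by $\wedge,\vee,\exists$. By Lemma 2.1, a positive statement remains true when an embedding is applied to all its parameters.

Let $\kappa_i=\operatorname{cr}j_i$. Then $j_i$ fixes $\kappa_k$ for $k<i$ and sends it to $\kappa_{k+1}$ for $k\ge i$. Powers refer to composition, and a zeroth power is omitted.

A *cell* is a pair of ordinals $C=(C_0,C_1)$ with $C_0<C_1$. Write $\alpha\lhd C$ if there is an embedding $e$ with
$$\operatorname{cr}e=\alpha,\qquad e(\alpha)=C_0,\qquad e(C_0)\le C_1.$$

**Lemma 2.2.**

1. *If $\alpha\lhd C$, $\;C_0\lhd C'$ and $C_1\le C'_0$, then $\alpha\lhd C'$.*
2. *If $i<k$, then $\kappa_i\lhd(\kappa_k,\kappa_{k+1})$.*

**Proof.** For (1), if $e$ and $u$ witness the two hypotheses, then $u\cdot e$ witnesses the conclusion. For (2), take $j_{i+1}^{\,k-i-1}\cdot j_i$. $\square$

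## 3 A theory of ordinals with a shift

The first-order theory $\mathsf O$ has a linear order $<$, constants $\alpha_0<\alpha_1<\alpha_2$, and predicates $H_1,H_2,\dots$. A formula is *bounded* if all its quantifiers have the form $Qu<v$. The further axioms are the following.

- *Induction.* Transfinite induction along $<$ for all formulas.
- *Recursion.* $H_i(t,\vec x)\leftrightarrow\psi_i(t,\vec x)$. Here $\psi_i$ is bounded, has no constants, and contains only predicates $H_l$ with $l\le i$. The first argument of every occurrence of $H_i$ in $\psi_i$ is a variable bound by a quantifier $Qu<t$. There is a predicate for every such definition.
- *Shift.* For bounded $\chi$ without constants,
$$\forall\vec x<\alpha_0\,\bigl(\chi(\vec x,\alpha_1,\alpha_2)\to\chi(\vec x,\alpha_0,\alpha_1)\bigr).$$

Applying Shift to $\neg\chi$ gives the converse implication.

**Lemma 3.1.** *$\mathsf O$ interprets ZFC, and the natural numbers of the interpretation are definably isomorphic to the finite elements of the order.*

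**Proof.** Let $\mathfrak M_z$ be the segment below $z$, with all predicates defined by recursions whose quantifiers range over that segment. These predicates take $z$ as an extra argument, so statements about $\mathfrak M_z$ are bounded formulas in $z$. Put $\mathfrak M=\mathfrak M_{\alpha_2}$.

Shift gives the scheme $\mathfrak M_{\alpha_0}\prec\mathfrak M_{\alpha_1}$. Each instance is a bounded statement about $(\alpha_0,\alpha_1)$, so a second application gives $\mathfrak M_{\alpha_1}\prec\mathfrak M$. Consequently:

(a) An element definable in $\mathfrak M$ from parameters below $\alpha_1$ is below $\alpha_1$.

In particular $\mathfrak M$ has no last element, $\alpha_1$ is a limit, and $\omega<\alpha_1$. We also have:

(b) An element $y<\alpha_1$ definable in $\mathfrak M$ from $\alpha_1$ and parameters $\vec x<\alpha_0$ is below $\alpha_0$.

Indeed, by Shift some $y'<\alpha_0$ satisfies the same definition in $\mathfrak M_{\alpha_1}$, with $\alpha_0$ in place of $\alpha_1$. Shift with the parameters $\vec x,y'$ gives $y'=y$.

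Now let $\kappa$ be $\alpha_1$ or $\alpha_2$. No map from a proper initial segment of $\kappa$ cofinally into $\kappa$ is definable in $\mathfrak M$ with parameters. Otherwise take the lexicographically least domain and parameters for the given formula. For $\kappa=\alpha_2$, (a) puts the domain, and then every value, below $\alpha_1$. For $\kappa=\alpha_1$, (b) puts them below $\alpha_0$.

With this boundedness, recursion defines total ordinal arithmetic in $\mathfrak M$, and hence a coding of finite sequences. A further recursion defines truth for the ramified language of the constructible hierarchy, as in [Ta, KK]. The resulting structure has the elements of $\mathfrak M$ as its ordinals. It satisfies extensionality, foundation, pairing, union, infinity and bounded separation. Boundedness gives collection. Iterating boundedness $\omega$ times gives reflection to levels of the hierarchy, and hence full separation.

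Pass to the constructible universe of this structure. There $\alpha_1$ is a cardinal, so by (a) there is no largest cardinal. Condensation now gives the power set axiom, and choice holds as usual. $\square$

## 4 A reflection calculus on diagrams

### 4.1 Terms and sentences

A *diagram* is a finite linear order $X$, whose elements are called *atoms*. *Terms* over $X$ are built from atoms by the symbols
$$0,\quad (\cdot)+1,\quad \rho,\quad \oplus,\quad E,\quad V$$
of arities $0,1,\ell,2,2,2$, where $\ell$ is fixed below. Order the symbols as listed, and put the atoms above them as constants.

Terms are compared by the lexicographic path order [BN]. That is, $f(\vec s)<g(\vec t)$ iff one of the following holds:

- $f(\vec s)\le t_i$ for some $i$;
- all $s_i<g(\vec t)$, and $(f,\vec s)$ lexicographically precedes $(g,\vec t)$.

This order is linear, proper subterms are smaller, and every symbol is strictly monotone in each argument. The term $t+1$ is the successor of $t$. For an atom $x$, we have $t<x$ iff all atoms of $t$ are below $x$. If $s\le t$, then every atom of $s$ is at most some atom of $t$. Order embeddings $h$ of diagrams act on terms and preserve their order. If $h(x)\le x$ for all atoms, then $ht\le t$.

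Fix a finite set of bounded formulas without constants, in negation normal form. Assume that, up to substitution of variables, it is closed under subformulas, negation, and passage from $H_i$ to $\psi_i$. A *sentence* over $X$ results from one of these formulas by substituting atoms for the free variables. The following sentences are *conjunctive*:

- true literals in $<$ and $=$, with no components;
- $A\wedge B$, with components $A$ and $B$;
- $\forall u<x\,A(u)$, with components $A(y)$ for $y<x$ in $X$ or in an extension of $X$;
- $H_i(t,\vec x)$, with the component $\psi_i(t,\vec x)$.

Their negations are *disjunctive* and have the negated components.

An occurrence of $H_i(u,\dots)$ in a sentence has *stage* $(i,u,1)$ if $u$ is an atom. If $u$ is a variable, follow its chain of quantifier bounds to an atom $t$; the stage is then $(i,t,0)$. The stage of a sentence is the lexicographically largest stage of an occurrence, or $(0,0,0)$ if there is none.

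The *shape* of a sentence is what remains when its atoms are erased. Number the pairs of mutually negated shapes so that proper subformulas get smaller numbers. Define
$$\operatorname{rk}A=\rho(\text{stage},\ \text{number of the shape},\ \text{list of atoms},\ \epsilon).$$
Here numbers are written as closed terms, the list is padded with zeros, and $\epsilon$ is $0$ for conjunctive and $1$ for disjunctive $A$. This fixes $\ell$. The definition of the order gives:

- **(R1)** $\operatorname{rk}$ is injective and commutes with order embeddings.
- **(R2)** A component of $A$ and its negation have smaller ranks than both $A$ and $\neg A$.
- **(R3)** If $C$ is conjunctive, then $\operatorname{rk}C<\operatorname{rk}\neg C$, and $\operatorname{rk}B<\operatorname{rk}C$ implies $\operatorname{rk}\neg B<\operatorname{rk}C$.

For a finite set $\Gamma$ of sentences, $\Gamma<r$ means that all its members have rank below $r$. We write $\Gamma_{<r}$ for the set of members of rank below $r$, and $\neg\Gamma$ for the set of their negations taken over all of $\Gamma$.

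### 4.2 Conditions and moves

An *arc* is a triple of atoms $x_0<x_1<x_2$. An order embedding $h$ of $X$ into an extension of $X$ is *admissible* for this arc if
$$h(x)\le x\ \text{ for all }x,\qquad h(x)=x\ \text{ for }x<x_0,\qquad h(x_1)=x_0,\qquad h(x_2)=x_1.$$
There is also a *trivial arc*, for which only the inclusion is admissible.

A *condition* is a finite set of arcs and boxes. A *box* is an expression $\langle v,a\rangle Q$, where $v,a$ are terms and $Q$ is a condition. We call $v$ its *grade*. Informally, the box says that $Q$ can be used for $a$ more steps while reflecting information of grade below $v$.

A *$c$-move* $m$ in a condition $P$ has an arc and a grade, which is a term or $\infty$. To each $h$ admissible for its arc it assigns a set of boxes $m(h)$. Moves are generated as follows.

- **(M1)** The trivial arc, and each arc in $P$, gives a $c$-move of grade $\infty$ with $m(h)=\varnothing$.
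- **(M2)** Let $m$ be a $c$-move in $P$ of grade above $v$, and let $Q\subseteq P$ and $v<a<c$. Then $h\mapsto m(h)\cup\{h(\langle v,a\rangle Q)\}$ is a $c$-move in $P$ with the same arc and grade.
- **(M3)** Let $\langle v,a\rangle Q\in P$ and $b<a$, and let $m$ be a $b$-move in $Q$ of grade $v'$. Then $h\mapsto\{\langle v,b\rangle(Q\cup m(h))\}$ is a $c$-move in $P$ with the same arc and grade $\min(v,v')$.

A $c$-move in $P$ remains a move when $c$ or $P$ is increased.

### 4.3 Derivations

A judgement has the form $X,P\vdash^a_r\Gamma$, with all its parts over $X$. We omit $X,P$ when they do not change. The *basic rules* infer this judgement from the following premises.

- **(Rep)** $\vdash^b_r\Gamma$, where $b<a$.
- **($\vee$)** $\vdash^b_r\Gamma,B$, where $b<a$ and $B$ is a component over $X$ of a disjunctive member of $\Gamma$.
- **($\wedge$)** For a fixed conjunctive member of $\Gamma$ and each of its components $B$ over an extension $Y$, a premise $Y,P\vdash^b_r\Gamma,B$ with some $b<a$ over $Y$.
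- **(Ref)** Fix $b<a$, a $b$-move $m$ in $P$, and a set $\Phi<r$ whose ranks are below the grade of $m$. The *left* premises are $\vdash^b_r\Gamma,A$ for $A\in\Phi$. The *right* premises are
$$Y,\,P\cup m(h)\vdash^b_r\Gamma,(\neg h\Phi)_{<r}\qquad\text{for all admissible }h:X\to Y.$$

In ($\wedge$) and (Ref) we list only minimal extensions, up to isomorphism over $X$. The premises for other extensions follow by the rule (Weak) below. So every rule has finitely many premises. Cut is the case of (Ref) with the trivial arc, $m(h)=\varnothing$ and $\Phi=\{A\}$.

The *auxiliary rules* are as follows.

- **(Weak)** From $X,P\vdash^a_r\Gamma$ infer $X',P'\vdash^{a'}_{r'}\Gamma'$, given an order embedding $g:X\to X'$ with $gP\subseteq P'$, $ga\le a'$, $gr\le r'$ and $g\Gamma\subseteq\Gamma'$.
- **(Inv)** From $\vdash^a_r\Gamma,C$ infer $\vdash^a_r\Gamma,B$, where $B$ is a component over $X$ of a conjunctive $C$.
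- **(Box)** From $X,P\vdash^a_r\Gamma$ infer $X,\{\langle r,a'\rangle P\}\vdash^a_r\Gamma$, where $a\le a'$.
- **(Red)** Let $D$ be disjunctive of rank $r$, let $\Phi<r$, and let $m$ be a $b$-move in $P$ of grade above $r$. Infer $\vdash^{b\oplus c}_r\Gamma$ from the main premise $\vdash^c_r\Gamma,D$, the premises $\vdash^b_r\Gamma,A$ for $A\in\Phi$, and the premises $Y,P\cup m(h)\vdash^b_r\Gamma,(\neg h\Phi)_{<r},\neg hD$ for admissible $h$.
- **(Step)** From $\vdash^a_{r+1}\Gamma$ infer $\vdash^{E(r,a)}_r\Gamma$, where $r$ is the rank of a sentence over $X$ and $\Gamma<r+1$.
- **(Elim)** From $\vdash^a_\lambda\Gamma$ infer $\vdash^{V(\lambda,a)}_r\Gamma$, where $\Gamma<r\le\lambda$.

*Derivations* are finite trees built from these rules and from *axioms*. Each axiom must come with an *unfolding*. This is a derivation of the axiom that ends in a basic rule, may use axioms again, and is found primitive recursively.

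Our first axioms are the identities $\vdash^{0\oplus\operatorname{rk}D}_0D,\neg D$ for disjunctive $D$. By (R2), they unfold by ($\wedge$) and ($\vee$) from the identities for the components. Two more families will be added in the proof of Theorem 2.

## 5 The reduction property

**Theorem 1.** *Every derivation can be transformed, primitive recursively, into a derivation of the same judgement that ends in a basic rule.*

**Proof.** We use recursion on the derivation. An axiom is replaced by its unfolding. If the last rule is auxiliary, we first make the derivation of its main premise end in a basic inference $I$. To *commute* means to apply the auxiliary rule to the premises of $I$ and then repeat $I$. We use (Weak) tacitly.

*(Weak).* Commute. A premise required over $X'$ comes from the premise for its restriction to $gX$.

*(Inv).* If $C$ is principal in $I$, apply (Inv) to the premise for $B$ and finish with (Rep). Otherwise commute.

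*(Box).* Commute. If $I$ is (Ref) with the $b$-move $m$, use the move $h\mapsto\{\langle r,b\rangle(P\cup m(h))\}$ given by (M3), and apply (Box) to the right premises with $a'=b$. The grade of this move still exceeds the ranks in $\Phi$.

*(Red).* If $D$ is not principal in $I$, commute. Otherwise $I$ has a premise $\vdash^{c'}_r\Gamma,D,B$, where $c'<c$ and $B$ is a component of $D$. By (Red) we get $\vdash^{b\oplus c'}_r\Gamma,B$. By (Inv), replace $\neg hD$ with $\neg hB$ in the remaining premises. Now apply (Ref) with $m$ and $\Phi\cup\{B\}$, all premises having height $b\oplus c'<b\oplus c$.

*(Step).* The sequents in all premises of $I$ have ranks at most $r$. Commute, unless $I$ is (Ref), with data $b,m,\Phi$. In that case apply (Step) to all premises of $I$, obtaining height $b'=E(r,b)$. There are two cases.

*Case 1: the sentence $D=\neg C$ of rank $r$ is disjunctive.* By (R3), $D\in\neg h\Phi$ is possible only if $C\in\Phi$ and $hC=C$. In such a right premise, remove $D$ by (Red) with the trivial arc, using the left premise $\Gamma,C$. All premises now have height at most $b''=b'\oplus b'$. If $D\notin\Phi$, apply (Ref). If $D\in\Phi$, apply (Red) with $m$ and $\Phi\setminus\{D\}$, followed by (Rep). Both are possible because $b''\oplus b'<E(r,a)$.

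*Case 2: the sentence $C$ of rank $r$ is conjunctive.* Then $C\notin\neg h\Phi$ for every $h$, since $\operatorname{rk}\neg C>r$. If $C\notin\Phi$, repeat $I$. If $C\in\Phi\cap\Gamma$, apply (Rep) to the left premise for $C$.

Otherwise $C\in\Phi$ and $\Gamma<r$. Put
$$\Phi'=(\Phi\setminus\{C\})\cup\neg\Gamma,\qquad m'(h)=m(h)\cup\{h(\langle r,b'\rangle P)\}.$$
By (R3), $\Phi'<r$. The grade of $m$ exceeds $r$, so $m'$ is a $(b'+1)$-move by (M2). We apply (Ref) with $\Phi'$ and $m'$, the premises having height $b'+1<E(r,a)$.

The new left premises are identities. Consider an admissible $h$. From the old left premise for $C$, (Box) followed by (Weak) along $h$ gives
$$Y,\,P\cup m'(h)\vdash^{b'}_r h\Gamma,\,hC,$$
because $hb'\le b'$ and $hr\le r$. If $\operatorname{rk}\neg hC<r$, cut this with the old right premise. Otherwise just weaken the old right premise. In both cases we obtain $\Gamma,(\neg h\Phi')_{<r}$, as required.

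*(Elim).* Commute, unless $I$ is (Ref) with $\Phi\ne\varnothing$. In that case let $r'$ be the largest rank below $\lambda$ of a member of $\Phi\cup\neg\Phi$. By (R3), $r'$ bounds the ranks in $\Phi$ and in every $(\neg h\Phi)_{<\lambda}$. If $r'<r$, commute.

Otherwise use (Elim) to lower the subscript in the premises of $I$ to $r'+1$, and repeat $I$. Then apply (Step), and apply (Elim) from $r'$ to $r$. The resulting height is
$$V\bigl(r',E(r',V(\lambda,b)+1)\bigr)<V(\lambda,a).$$
Finish with (Rep). $\square$

Let $X_0=\{\alpha_0<\alpha_1<\alpha_2<\alpha_3\}$ and $P_0=\{(\alpha_0,\alpha_1,\alpha_2)\}$. In the *descent game*, a position is a triple $(X,P,a)$. The player names a term $b<a$ over $X$ and a $b$-move $m$ in $P$. The opponent chooses an admissible $h$, and the next position is $(X\cup hX,\,P\cup m(h),\,b)$.

**Theorem 2.** *If ZFC proves a false $\Sigma_1$-sentence, then for some term $a_0$ the player has a primitive recursive strategy for playing forever from $(X_0,P_0,a_0)$.*

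**Proof.** Let the sentence be $\exists y\,\theta(y)$, with $\theta$ bounded. By Lemma 3.1, $\mathsf O$ proves $\exists y\,(\mathrm{Fin}(y)\wedge\theta^*(y))$. Here $\mathrm{Fin}$ defines the finite elements and $\theta^*$ is the translation of $\theta$.

Fix a finite fragment of $\mathsf O$ that proves this and also refutes $\theta^*$ for the $n$-th element, for each $n$. We describe that element by a chain of successors in free variables. The refutations can be found primitive recursively and made free of cuts, except on axioms. So a single finite set of formulas suffices for Section 4.1.

Read unbounded quantifiers as bounded by $\alpha_3$, and consider extensions of $X_0$ by atoms below $\alpha_3$. All ranks, and the heights of all identities, are below $\beta=E(0,\alpha_3)$. By the usual translation, a finite piece of first-order reasoning adds a finite number to a height $\ge\beta$, with subscript $\beta$.

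The order, equality and recursion axioms follow from true literals and identities. For Shift, apply (Ref) with the arc in $P_0$ and $\Phi=\{\chi(\vec x,\alpha_1,\alpha_2)\}$. All premises are weakened identities.

For induction, let $\mathrm{Prog}$ say that $\chi$ is progressive, and add the axioms
$$\vdash_\beta^{\beta\oplus(y+1)}\neg\mathrm{Prog},\ \chi(y)\qquad(y<\alpha_3).$$
To unfold one, use the axioms for $u<y$ to derive $\neg\mathrm{Prog},\forall u<y\,\chi(u)$ at height $\beta\oplus y$. Finitely many basic inferences complete the derivation. Thus the axioms of our fragment have heights $\beta'+i$ with $i$ finite, where $\beta'=\beta\oplus(\alpha_3+1)$.

For atoms $\alpha_3>y_0>\dots>y_n$, add the axiom
$$X,P_0\vdash_\beta^{\beta'\oplus(y_n+1)}\neg\theta^*(y_0),\ \neg\mathrm{Fin}(y_n),\ \{\neg\mathrm{Succ}(y_{i+1},y_i):i<n\}.$$
To unfold it, use the axioms for chains that are one atom longer. They give, at height $\beta'\oplus y_n$ and with the same side formulas, that $y_n$ has no finite immediate predecessor. If $y_n$ is finite, it is then the least element, so $y_0$ is the $n$-th element. The $n$-th refutation of $\theta^*$ completes the unfolding.

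The case $n=0$ gives $\forall y\,(\mathrm{Fin}(y)\to\neg\theta^*(y))$. A cut and (Elim) yield $X_0,P_0\vdash^{a_0}_0\varnothing$ for some $a_0$.

In position $(X,P,a)$ the player keeps a derivation of $X,P\vdash^a_0\varnothing$. By Theorem 1 it can be made to end in (Rep), or in (Ref) with $\Phi=\varnothing$. This inference supplies $b$, the move (an empty one for (Rep)), and a derivation for every answer. $\square$

## 6 Lifts

We now work in the algebra of Section 2. Fix $k$, and put $\delta_i=\kappa_{2i}$ and $\delta_i'=\kappa_{2i+1}$ for $i\le k$. Let $I$ be a finite interval of ordinals.

- $I$ is a *$0$-block over $\alpha$* if it contains cells $C,C'$ with $C_1<C'_0$, $\alpha\lhd C$ and $\alpha\lhd C'$.
- $I$ is an *$(i+1)$-block over $\alpha$* if there is $w$ with $\operatorname{cr}w=\delta_i$ such that, for $C=(w(\delta_i),w(\delta'_i))$, we have $\alpha\lhd C$ and $C_0,w(C_0)\in I$.
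- $I$ is a *marker* if it lies above $\delta_k'$ and is an $i$-block over $\delta_i$ for each $i\le k$.

For example, $[\kappa_n,\kappa_{2n+1}]$ is a marker whenever $n\ge2k+2$. This follows from Lemma 2.2, using the embeddings $w=j_{2i}^{\,n-2i}$.

A *state* is a finite list of named ordinals and embeddings, including a cell $Z$. To *lift* the state by $J$ is to replace every object by its $J$-image, keeping its name. We always have $\operatorname{cr}J>\delta_k'$, so all positive statements about the state and the $\delta_i,\delta'_i$ survive. The objects as they were before the lift are called *old*. They can be added to the state under new names, and this is how we shall obtain copies *below* given objects.

Two players, Builder and Supplier, act on the state. Builder may add objects. He may also *request a lift along $g$ at $x$*, provided that
$$\delta_k'<\operatorname{cr}g<x,\qquad x\lhd Z,\qquad g(x)\le Z_0.$$
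Supplier must then lift by some $J\equiv_xg$. Between requests she may make further lifts of her own.

Put $\mathrm{Ack}_0(N)=N+1$, and let $\mathrm{Ack}_{i+1}(N)$ be the result of applying $\mathrm{Ack}_i$ to $N$ exactly $N$ times. The play proceeds in rounds $n=0,1,\dots$. In round $n$ Builder makes at least one and at most $\mathrm{Ack}_k(N+n)-(N+n)$ requests. He must end the round by exhibiting a marker $M_{n+1}$ lying entirely below the marker $M_n$ of the state.

**Theorem 3.** *Suppose that initially $Z=(\kappa_z,\kappa_{z+1})$, that there are $N\geq 1$ disjoint markers below $\eta=\kappa_d$, and that $M_0$ lies strictly between $\eta$ and $Z_0$. Then Supplier can answer all requests in such a way that no play is infinite.*

**Proof.** Supplier keeps in the state the ordinal $\eta\lhd Z$, a list of disjoint *counting markers* below $\eta$, and $w_*=j_{2k}^{\,z-2k}$. This embedding has critical point $\delta_k$ and sends $(\delta_k,\delta_k')$ to $Z$. So $w_*M_n$ is a $k$-block over $Z_0$ lying above $Z_1$.

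She also keeps a stack of disjoint blocks over $Z_0$. At the start of round $n$ it consists of $w_*M_n$ alone.

Suppose the highest block is an $(i+1)$-block, with witness $w$ and cell $C$. If $M$ is a counting marker, then $wM$ lies between $C_1$ and $w(C_0)$. Since $w$ fixes $\delta_l,\delta_l'$ for $l<i$, the interval $wM$ is an $i$-block over $C_0$, and hence over $Z_0$ by Lemma 2.2. Supplier replaces the highest block by all these intervals $wM$.

When a lift along $g$ at $x$ is requested, she repeats this until the highest block is a $0$-block, with cells $C,C'$. By Lemma 2.2, some $u$ witnesses $x\lhd C'$. She lifts by $J=u\cdot g$. Then $J\equiv_xg$, and
$$J(C'_0)=u(g(x))\le u(C'_0)\le C'_1.$$

After Builder has added the old objects he wants, she lifts by a witness $u'$ of $\eta\lhd C$. Here again $u'(C_0)\le C_1$. The counting markers are fixed, and the old $M_0$ now lies above them and below $\eta$. She adds it to her list and deletes the $0$-block.

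So each request raises the count by one. By induction on $i$, an $i$-block first used at a count $N'$ lasts until the count is $\mathrm{Ack}_i(N')$. Supplier starts round $n$ with $N+n$ counting markers, discarding any surplus. Hence the stack lasts for the whole round.

Let $B$ be the initial value of $w_*(Z_0)$. The inequalities $J(C'_0)\le C'_1$ and $u'(C_0)\le C_1$ show that the unused part of the stack, and the left end of $w_*M_n$, never exceed $B$. This remains true at the start of a new round, because $M_{n+1}$ is below $M_n$. Hence $Z_0\le B$ throughout.

But every lift has critical point below $Z_0$, so it strictly increases the natural number $Z_0$. $\square$

## 7 Interpreting the calculus

In this section "we obtain" means that Builder can achieve something by requesting lifts, whatever Supplier does. The state contains the ordinal $\eta>\delta'_k$.

### 7.1 Frames and links

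A *frame* is a triple $F=(\Omega,\Omega^+,w)$ such that $\eta\lhd(\Omega,\Omega^+)$ and $\Omega^+<w(\eta)$. A *point* of $F$ is an ordinal $y\ge\eta$ with $y\lhd(\Omega,\Omega^+)$. The frame is *under* a cell $C$ if
$$\Omega\lhd C,\qquad w(\Omega)\lhd C,\qquad w(\Omega^+)\le C_0.$$
A *subframe* of $F$ is a frame $K=(\Omega_K,\Omega_K^+,w_K)$ under $(\Omega,\Omega^+)$. By Lemma 2.2, points and subframes of $K$ are points and subframes of $F$, and $K$ is under $Z$ if $F$ is. All frames below are under $Z$.

Let $p$ be a point of $F$. A *link* $g:K\to F$ of *level* $p$ is an embedding with $\operatorname{cr}g>\eta$ such that
$$g(\Omega_K)=\Omega,\qquad g(\Omega_K^+)=\Omega^+,\qquad g\cdot w_K\equiv_{w(p)}w,\qquad g(w(p))<w(\Omega).$$
It then has every smaller level as well. It is *straight* if $\operatorname{cr}g=\Omega_K$.

A *configuration* in $F$ is a finite list of ordinals below $\Omega$, subframes of $F$, and links from these subframes to $F$. Its *description* may record:

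- which of the ordinals are points;
- the levels and critical points of the links, and equations $g(x)=y$, in terms of the listed ordinals;
- any positive statement about the listed ordinals, the subframes, $\eta$ and the $\delta_i,\delta_i'$.

**Lemma 7.1.** *Let $g:K\to F$ be a link of level $p$.*

*(Down) Given a configuration in $F$ with levels below $p$, we obtain by at most two requests a configuration in $K$ with the same description. The map $h$ between the two lists of ordinals preserves order, satisfies $h(y)\le y$, and fixes the ordinals below $\operatorname{cr}g$. If $g(x)=y$ for listed $x,y$, then $h(y)=x$.*

*(Up) If $g$ is straight, then every configuration in $K$ with levels below $p$ gives a configuration in $F$ with the same ordinals and description.*

**Proof.** *(Down).* We first arrange that every listed link $f:K'\to F$, of level $q<p$, satisfies
$$f(w(q))<w(p).\tag{1}$$

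Let $e$ witness $p\lhd(\Omega,\Omega^+)$. Then $w\cdot e$ witnesses $w(p)\lhd(w(\Omega),w(\Omega^+))$. In particular $w(p)\lhd Z$. Request a lift along $w\cdot e$ at $w(\Omega)$. The answer $J$ has critical point $w(p)$, and $J(w(p))\ge w(\Omega)$. It fixes $\Omega$, $\Omega^+$, $w(q)$ and all listed ordinals.

By Lemma 2.1(3), $J$ does not change $w$ or $w_{K'}$ modulo $\equiv_{w(p)}$. So the *old* $f$ is a link of level $q$ between the new frames, with the same critical point and listed values. Since $f(w(q))<w(\Omega)\le J(w(p))$, it satisfies (1). We use the old links in place of the new ones.

Next request a lift along $g$ at $w(p)$, and let $J$ be the answer. In terms of the objects before this lift, the new frame $K$ is
$$(\Omega,\Omega^+,w'),\qquad\text{where }\ w'=J\cdot w_K\equiv_{w(p)}w.$$
So the old points and subframes of $F$ are points and subframes of the new $K$. For $q<p$ we have $w'(q)=w(q)$, and also $w'(\Omega)\ge w(p)$. By (1), each old $f$ is a link of level $q$ to the new $K$.

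The old configuration is therefore the required one, with $h(J(y))=y$. The properties of $h$ follow from $J\equiv_{w(p)}g$.

*(Up).* Apply $g$ to the configuration. This fixes its ordinals and preserves its description. Let $f:K'\to K$ have level $q<p$. Then $g(w_K(q))=(g\cdot w_K)(q)=w(q)$. Hence
$$(g\cdot f)\cdot(g\cdot w_{K'})\equiv_{w(q)}g\cdot w_K\equiv_{w(q)}w$$
and
$$(g\cdot f)(w(q))=g(f(w_K(q)))<g(\Omega)<w(\Omega).$$
So $g\cdot f$ is a link to $F$ of level $q$. $\square$

Write $L(u,v)$ if there is a straight link to $F$ with critical point $u$ and level $v$. Applying (Down) and then (Up) gives the first part of the next corollary. For the second, copy the link itself, regarded as having level $v'$.

**Corollary 7.2.** *Assume $L(u,v)$.*

1. *For any configuration in $F$ with levels below $v$, we obtain a copy in $F$ whose ordinals lie below $u$. The listed ordinals already below $u$ are fixed.*
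2. *If $v'<\min(u,v)$ is a point, we obtain a point $u'<u$ with $L(u',v')$, above any given ordinal below $u$.*

### 7.2 Representing terms by points

Let $\vec y=(y_1,\dots,y_n)$ be points below $p$, where $n=\ell+1$. Say that *$q$ codes $\vec y$ over $p$* if there are points
$$p<u_n<z_n<\dots<u_1<z_1<q_1<\dots<q_n=q$$
with $L(u_i,y_i)$, $L(z_i,p)$ and $L(q_i,u_i)$ for all $i$.

**Lemma 7.3.** *Suppose that $q$ codes $\vec y$ over $p$, and that $\vec y\,'$ is a lexicographically smaller tuple of points below $p$. Then we obtain $q'<q$ coding $\vec y\,'$ over $p$.*

**Proof.** Let $i$ be the first index with $y'_i<y_i$. We use Corollary 7.2(2) repeatedly. Insert $u'_i$ just below $u_i$, with level $y_i'$. For $l>i$, insert $u'_l$ just below $z_l$, with level $y'_l$. All these points are below $u_i$. So we can insert $q'_i<\dots<q'_n$ just below $q_i$, with $L(q'_l,u'_l)$. Keep the remaining points. $\square$

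Let $T$ be a finite set of terms, closed under subterms, whose atoms are points of $F$. A *valuation* of $T$ in $F$ consists of:

- points $d_f$ for the six symbols $f$, in their order, and a larger point $d_*$;
- an order-preserving map $\pi$ from $T$ to points above $d_*$ and above all atoms of $T$.

Put $[x]=(d_*,x)$ for atoms and $[f(\vec t)]=(d_f,\pi\vec t)$ for other terms, padded with $\eta$ to length $n$. We require that for each $t\in T$ some $q$ codes $[t]$ over $\pi t$ and satisfies $L(\pi t,q)$.

**Lemma 7.4.** *Suppose that $t<\max T$ and that the atoms of $t$ are points of $F$. Then we obtain an extension of the valuation to $t$ and its subterms.*

**Proof.** By adding subterms one at a time, we may assume that $t\notin T$ and that its proper subterms are in $T$. Let $t^+$ be the least member of $T$ above $t$. Let $p=\pi t^+$, and let $q$ be the corresponding code.

The proper subterms of $t^+$ are below $t$. By the definition of the term order, $[t]$ lexicographically precedes $[t^+]$, and its entries are below $p$. Lemma 7.3 gives $q'<q$ coding $[t]$ over $p$.

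The links witnessing this, and the link witnessing $L(p,q')$, have levels below $q$. Copy them below $p$ by Corollary 7.2(1), fixing all points of the valuation that are below $p$. Let $\pi t$ be the copy of $p$. $\square$

A point $p$ *represents* $t$ in $F$ if $p=\pi t$ for a valuation in some subframe $K$ that has a straight link to $F$ of level $\eta$. Then $p>\eta$. This statement involves only one link to $F$, of level $\eta$, so it can be included in any configuration with levels below a point other than $\eta$.

A link has *grade* $t$ if it has a level that represents $t$.

**Lemma 7.5.** *Let $p$ represent $t$ in $F$, and let $t'<t$ be a term whose atoms are points of $F$. Then we obtain $p'<p$ representing $t'$. Consequently, a link of grade $t$ can be given grade $t'$. A link of grade $t'$ can be made to have this grade at a level that is below $p$ and not above its previous level.*

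**Proof.** The atoms of $t'$ are below $\Omega_K$. So (Down) along the link of level $\eta$ fixes them and makes them points of $K$. Apply Lemma 7.4 in $K$. For the last claim, use the smaller of $p'$ and the previous level. $\square$

We refer to these operations as *lowering*.

### 7.3 Conditions

We now take diagrams to be finite sets of points. Let $x$ be a point of $F$. An *$(x,a)$-reserve* in $F$ is a straight link to $F$ of grade $x\oplus a$ whose critical point is above $x$.

We write $F\models_xP$ if every member of $P$ holds in the following sense.

- An arc $(x_0,x_1,x_2)$ holds if there are links $g,s:K\to F$, with a common level representing $x$, such that $s$ is straight, $\operatorname{cr}g=x_0$, $g(x_0)=x_1$ and $g(x_1)=x_2$.
- A box $\langle v,a\rangle Q$ holds if there are a straight link $K\to F$ of grade $v$ and a point $x'$ of $K$ above all atoms of the box, such that $K\models_{x'}Q$ and $K$ has an $(x',a)$-reserve.

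The clause for boxes does not depend on $x$. Everything it says about the inside of $K$ is a positive statement about $K$. So the witnesses for $F\models_xP$ form a configuration in $F$, and the links inside $K$ do not count towards its levels.

**Lemma 7.6.** *Let $X$ be a finite set of points of $F$, and let $m$ be a $c$-move in $P$ over $X$. Suppose that $F\models_xP$, that $F$ has an $(x,c)$-reserve, and that all atoms of $P$ and $c$ are below $x$. Let $S$ be a finite set of boxes over $X$ that hold in $F$, with grades below $x$ and below the grade of $m$.*

*Then we obtain an admissible $h$ from $X$ to the points of $F$ such that $m(h)\cup hS$ holds in $F$. The levels of the links witnessing $hS$ are at most the corresponding levels for $S$.*

**Proof.** We use induction on the generation of $m$.

*(M1).* For the trivial arc there is nothing to do. Otherwise let $g,s$ witness the arc, with level $p$. Lower the levels for $S$ below $p$. Apply (Down) along $g$, with all of $X$ listed, and then (Up) along $s$.

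*(M2).* Suppose the move adds a copy of $\langle v,a\rangle Q$. It suffices to make this box hold in $F$, since we can then add it to $S$ and use the induction hypothesis.

Let $s:K\to F$ be the reserve, with level $p$ representing $x\oplus c$. The links witnessing $Q$ have grades at most $x$, so we can lower their levels below $p$. We can also regard $s$ as an $(x,a)$-reserve with a level below $p$. Apply (Down) along $s$ to all these witnesses.

The ordinals up to $x$ are fixed. Hence $x$ is a point of $K$, $\;K\models_xQ$, and $K$ has an $(x,a)$-reserve. Finally, give $s$ the grade $v$.

*(M3).* Let $m'$ be the inner $b$-move in the box $\langle v,a\rangle Q$. Let $s:K\to F$ and $x'$ witness this box, where $s$ has level $p$. Lower the levels for $S$ below $p$, and apply (Down) along $s$, with all of $X$ listed. This gives $h_1$ such that $h_1X$ consists of points of $K$ and $h_1S$ holds in $K$.

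All atoms of $Q$, $b$ and $m'$ are below $x'$, by the restrictions in (M2) and (M3). So $h_1$ fixes them. Lower the reserve of $K$ to an $(x',b)$-reserve. The induction hypothesis in $K$, applied to $h_1X$ and $h_1S$, gives a map $h_2$.

Then $h=h_2\circ h_1$ is admissible, and $m'(h)=m'(h_2)$. The same $s$ and $x'$ witness $\langle v,b\rangle(Q\cup m'(h))$ in $F$. The levels for $hS$ in $K$ are below $p$, so (Up) makes $hS$ hold in $F$. $\square$

**Remark 7.7.** Lemmas 7.4 and 7.5 use $O(\ell)$ requests for each subterm added. Each inductive step of Lemma 7.6 lowers each relevant link a bounded number of times. So the number of requests has a primitive recursive bound in terms of $\ell$ and the syntactic sizes of $P,c,m,S$. This bound does not depend on $k$ or on the ordinals involved.

## 8 Reflection for ZFC

**Theorem 4.** *$\mathrm{PA}+\mathrm{LT}$ proves that every $\Sigma_1$-sentence provable in ZFC is true.*

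**Proof.** Suppose that ZFC proves a false $\Sigma_1$-sentence. Take $a_0$ and the strategy from Theorem 2. We turn the strategy into an infinite play for Builder, contrary to Theorem 3.

*The play.* Suppose the initial state contains a frame $F$ under $Z$, with points $\alpha_0<\dots<\alpha_3<x$, such that:

1. $F\models_xP_0$, and $F$ has an $(x,a_0)$-reserve;
2. there is a valuation $\pi$ in $F$ defined on $a_0$;
3. a marker $M_0$ lies between $\pi a_0$ and $\Omega$.

At the start of round $n$, Builder has a position $(X_n,P_n,a_n)$ of the descent game with $F\models_xP_n$, and $M_n$ lies above $\pi a_n$. The strategy gives $a_{n+1}<a_n$ and a move, which is in particular an $a_0$-move.

Builder obtains the opponent's answer $h$ from Lemma 7.6, with $S=\varnothing$. All atoms stay below $x$, and $F\models_xP_{n+1}$. He extends $\pi$ to $a_{n+1}$ by Lemma 7.4. Finally he applies Corollary 7.2(1) at $\pi a_n$ to the marker $M_0$. This gives a marker $M_{n+1}$ between $\pi a_{n+1}$ and $\pi a_n$, hence below $M_n$.

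The strategy is primitive recursive, and there are finitely many possible answers up to isomorphism at each step. By Remark 7.7, the number of requests in round $n$ has a primitive recursive bound. Choose $k$ and $N$ so that this bound is at most $\mathrm{Ack}_k(N+n)-(N+n)$ for all $n$.

*The initial state.* Choose $\eta=\kappa_d$ above $N$ disjoint markers. For $n>d$, let $G_n$ be the image of the triple $(\kappa_{d+1},\kappa_{d+2},j_d^{\,3})$ under $j_{d+1}^{\,n-d-1}$. The law $a\circ b=(a\cdot b)\circ a$ gives
$$j_i\circ j_{d+1}^{\,n-d-1}=j_{d+1}^{\,n-d}\qquad(d<i\le n).$$
So each such $j_i$ sends $G_n$ to $G_{n+1}$.

Let $F_n$ be the image of $G_n$ under $j_{n+3}^{\,n}$. It is a frame with
$$\Omega=\kappa_n,\quad\Omega^+=\kappa_{n+1},\quad w(\eta)=\kappa_{n+2},\quad w(\Omega)=\kappa_{2n+3},\quad w(\Omega^+)=\kappa_{2n+4}.$$
Its embedding $w$ agrees with that of $G_n$ modulo $\equiv_{\kappa_{n+3}}$, and $w(p)<\kappa_{n+3}$ for every point $p$.

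Let $n\ge2l+4$, where $l>d$. Then $F_l$ is a subframe of $F_n$. Suppose $g$ is a composition of $n-l$ embeddings $j_i$ that sends $G_l$ to $G_n$ by the steps just described. Then $g(\kappa_{l+3})=\kappa_{n+3}$ and $g(\kappa_{n+3})\le\kappa_{2n+3}$. Hence $g$ is a link $F_l\to F_n$ of *every* level. There are two useful instances.

- The link $j_l^{\,n-l}$ is straight. So $L(\kappa_l,v)$ holds in $F_n$ for every point $v$.
- For $l\ge d+3$, the link $j_{l+1}^{\,n-l-1}\circ j_{d+1}$ has critical point $\kappa_{d+1}$. It sends $\kappa_{d+1}$ to $\kappa_{d+2}$ and $\kappa_{d+2}$ to $\kappa_{d+3}$.

Put $\alpha_i=\kappa_{d+1+i}$ for $i\le3$, and $x=\kappa_{d+5}$. By the first instance, any finite set of terms over these atoms that is closed under subterms has a valuation in $F_n$ for all large $n$. One simply chooses the required points among the $\kappa_l$ in the required order, independently of $n$.

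Take a frame $F_l$ with a valuation defined on $x$ and $x\oplus a_0$. Then take $F=F_n$ with $n$ large enough for it to have $F_l$ as a subframe, a valuation of $a_0$, and a marker between $\pi a_0$ and $\Omega$. The two kinds of links give condition 1. Finally put $Z=(\kappa_z,\kappa_{z+1})$, where $z=2n+4$. The hypotheses of Theorem 3 hold, and we have the desired contradiction.

*Formalization.* All objects in the argument are finite. Under LT the operations of Section 2 are recursive, and positive statements are uniformly $\Sigma_1$. Both players can therefore choose least witnesses. The argument uses only arithmetical induction and the totality of the functions $\mathrm{Ack}_k$, so it takes place in $\mathrm{PA}+\mathrm{LT}$. $\square$

By the second incompleteness theorem and Laver's theorem we obtain the following.

**Corollary 8.1.** *If ZFC is consistent, it does not prove that the periods of the Laver tables are unbounded. If there is a nontrivial elementary embedding $V_\lambda\to V_\lambda$, this statement is true and independent of ZFC.*

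**Corollary 8.2.** *Assume LT, and let $f(i)$ be the least $n$ such that the first row of $A_n$ has period at least $2^i$. Then no provably total computable function of ZFC bounds $f$.*

**Proof.** Suppose that $g$ does. The assertion that the first row of $A_{g(i)}$ always has period at least $2^i$ is a true $\Pi_1$-sentence $\sigma$. The theory $\mathrm{ZFC}+\sigma$ proves LT. By Theorem 4 it proves $\Sigma_1$-reflection for ZFC, and hence its own consistency. So ZFC proves the false $\Sigma_1$-sentence $\neg\sigma$, contrary to Theorem 4. $\square$

**Open question.** Our interpretation of set theory goes through the constructible universe. Does LT imply the consistency of a measurable cardinal?
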